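# Optimal Parallel Basis Finding in Minor-Closed Classes of Matroids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how many adaptive rounds of polynomially many independence queries are needed to find a basis of an $m$-element matroid. Khanna, Putterman, and Song proved that the answer is $\Theta(\log m)$ for graphic matroids. Chandrasekaran, Chekuri, and Zhu, and independently Streit, recently extended this to regular matroids.

We give an $O(\log m)$-round algorithm for *every* minor-closed class that contains neither all uniform matroids nor all matroids representable over some finite field. This includes every proper minor-closed class of binary matroids. The algorithm is randomized in general, and has a non-uniform deterministic version for representable matroids. Matching lower bounds yield a trichotomy: a class closed under minors and direct sums needs at most one round, $\Theta(\log m)$ rounds, or $\widetilde\Omega(m^{1/3})$ rounds. For regular matroids we also give a *uniform* deterministic algorithm with $O(\log m)$ rounds.

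Our main tool is that the near-minimum circuits in these classes have bounded VC-dimension. This also gives a randomized polynomial-time algorithm for girth, proving the randomized form of a conjecture of Geelen, Gerards, and Whittle.

## 1 Introduction

Finding a basis of a matroid is a basic test of how much adaptivity an optimization problem requires. In the model of Karp, Upfal, and Wigderson [KUW88], an algorithm knows only the ground set $E$ of a matroid $M$, with $|E|=m$. In each round it submits $\mathrm{poly}(m)$ subsets of $E$ and learns which of them are independent.

General matroids require $\Omega((m/\log m)^{1/3})$ rounds [KUW88]. The upper bound was improved from $O(\sqrt m)$ to $\widetilde O(m^{7/15})$ in [KPS25a], and later to $\widetilde O(m^{1/3})$ [KPS26].

Structured matroids can be much easier. Khanna, Putterman, and Song [KPS25b] showed that graphic matroids need $\Theta(\log m)$ rounds, with a non-uniform deterministic upper bound. They conjectured a circuit counting bound that would extend their randomized algorithm to regular and max-flow min-cut matroids. Chandrasekaran, Chekuri, and Zhu [CCZ26] proved it for regular matroids, and state that their method also handles bounded-rank perturbations of these. Streit [Str26] proved it for all binary 1- and 2-sums of regular and bounded-size matroids, which include the max-flow min-cut matroids.

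Both proofs reduce to graphs through Seymour's decomposition. The authors of [CCZ26] ask whether random deletion works in every proper minor-closed class of binary matroids. We answer this question, and the broader question of which classes admit a logarithmic number of rounds.

### 1.1 Our Contributions

**Minor-Closed Classes.** There are only two obstructions.

**Definition 1.1.** A minor-closed class of matroids is *tame* if it omits some uniform matroid and, for each finite field $\mathbb F$, omits some $\mathbb F$-representable matroid.

Every proper minor-closed class of binary matroids is tame, because $U_{2,4}$ is representable over every finite field except $\mathbb F_2$. Other examples are the proper minor-closed classes over any prime field, and the real-representable matroids with no $U_{k,2k}$-minor. Members of a tame class need not be representable.

**Theorem 1.2.** *For every tame class $\mathcal M$ there is a constant $K_0\ge2$ such that the following holds whenever $K_0\le K\le m$. A randomized algorithm finds a basis of any $m$-element matroid in $\mathcal M$ in*
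$$O(\log m/\log K)$$
*rounds of at most $m^K$ queries each. It reports failure with probability at most $2^{-m}$ and is otherwise correct. For the members of $\mathcal M$ that are representable over some field, a non-uniform deterministic algorithm achieves the same bounds.*

Taking $K=K_0$ gives $O(\log m)$ rounds and polynomially many queries. For classes closed under direct sums, both the hypothesis and the bound are optimal.

**Theorem 1.3.** *Let $\mathcal M$ be closed under minors and direct sums. Consider randomized algorithms that make polynomially many queries per round and succeed with probability at least $1/2$.*

1. *If the circuits in $\mathcal M$ have bounded size, one round suffices.*
2. *If $\mathcal M$ is tame and has arbitrarily large circuits, the optimal number of rounds is $\Theta(\log m)$. More generally, with $m^K$ queries per round it is $\Theta(\log m/\log K)$, for all $K_0\le K\le m$.*
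3. *If $\mathcal M$ is not tame, $\Omega((m/\log m)^{1/3})$ rounds are necessary.*

Closure under direct sums cannot be dropped here. The uniform matroids are not tame, but querying all prefixes of $E$ finds a basis in one round.

**Uniform Algorithms.** The deterministic algorithm of [KPS25b] receives its queries as advice. We remove the advice for all regular matroids, and hence for graphic and cographic matroids.

**Theorem 1.4.** *A uniform deterministic polynomial-time algorithm finds a basis of any regular matroid in $O(\log m)$ rounds of $\mathrm{poly}(m)$ independence queries.*

**Beyond Basis Finding.** The *girth* of a matroid is the size of a smallest circuit. We determine exactly which minor-closed classes have polynomially many near-minimum circuits.

**Theorem 1.5.** *Let $\mathcal M$ be tame, let $M\in\mathcal M$ have $m\ge2$ elements and girth $g$, and let $\alpha\ge2$. Then $M$ has at most $m^{\alpha^{O(1)}}$ circuits of size at most $\alpha g$. If $M$ is $\mathbb F_q$-representable, it has at most $m^{O(\alpha\log q)}$ such circuits.*

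*Conversely, if a minor-closed class is not tame, no polynomial in $m$ bounds even its number of minimum circuits.*

Geelen, Gerards, and Whittle [GGW15] conjectured that girth is computable in polynomial time in every proper minor-closed class of binary matroids. Geelen and Kapadia [GK18] gave randomized algorithms for perturbed graphic and cographic matroids. We obtain one for every class in the conjecture.

**Corollary 1.6.** *In every tame class, a smallest circuit can be found with high probability in polynomial time, using one round of independence queries.*

**Techniques and Comparison With Prior Work.** We keep the strategy of [KPS25b], which lists short circuits by sampling and deletes an element from each. Keeping a circuit inside a sample of small nullity is the approach of [CCZ26]. Davies, Hatzel, Knauer, McCarty, and Ueckerdt [DHKMU25] connected matroid growth rates with packing bounds for set systems, and Lemma 2.2 builds on that idea. The main new step is to apply such a bound to *unions of short circuits* and then pass to the dual matroid. Our exponents are far larger than the $2\alpha$ of [Str26] for regular matroids.

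For graphs, Putterman, Vadhan, and Zaripov [PVZ26] gave explicit derandomizations with nearly optimal parameters. Theorem 1.4 has optimal round complexity and covers all regular matroids.

### 1.2 Technical Overview

#### 1.2.1 Prior Work

Suppose the girth is at least $\ell$. The algorithm of [KPS25b] keeps each element with probability $m^{-\Theta(1/\ell)}$, so a given short circuit survives with probability $1/\mathrm{poly}(m)$. A counting bound and a symmetric-difference argument show that it then usually survives alone. In our setting no counting bound was known, and the symmetric difference of two circuits need not be dependent.

#### 1.2.2 Our New Algorithm

In a tame class, a matroid of rank $r$ is covered by $\mathrm{poly}(r)$ flats of bounded rank [GN15]. We use this fact twice. Applied to a contraction, it shows that a union of $j$ short circuits has nullity $\mathrm{poly}(j)$. Applied to the dual of that union, it shows that the Venn diagram of the $j$ circuits has only $\mathrm{poly}(j)$ nonempty cells.

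This bounds the VC-dimension, so there are polynomially many circuits of size at most $2\ell$. Random deletion can therefore double the girth. Each further doubling needs half the deletion rate of the previous one, so destroying *all* circuits costs only a constant factor more.

#### 1.2.3 Matching Lower Bounds

As in [KUW88, KPS25b], we hide a sequence of direct summands so that each round reveals only the next one. We give a single argument for three kinds of summand: disjoint circuits, uniform matroids, and random matrices over a finite field.

### 1.3 Organization

Section 2 gives the randomized algorithm and Section 3 the two derandomizations. Section 4 proves the lower bounds. Section 5 treats circuit counting and girth.

## 2 Randomized Algorithm for Tame Classes

Fix a tame class $\mathcal M$. All constants depend only on $\mathcal M$. Throughout, $m\ge2$ is an upper bound on the number of elements.

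### 2.1 Preliminaries

We use standard terminology [Oxl11]. A matroid with no circuits has infinite girth. The *nullity* $\nu(X)=|X|-r(X)$ is monotone, and it equals the rank of $(M|X)^*$. For disjoint sets $X$ and $Y$,
$$\nu(X\cup Y)=\nu(X)+\nu_{M/X}(Y).\tag{1}$$
A *$p$-sample* of a set keeps each element independently with probability $p$.

Geelen and Nelson [GN15, Theorem 1.1] proved the following. Let $a\ge1$, and suppose a minor-closed class contains neither all rank-$(a+1)$ uniform matroids nor all $\mathbb F_q$-representable matroids for any $q$. Then there is a constant $c$ such that each member of rank $r\ge1$ is covered by at most $r^c$ sets of rank at most $a$.

**Lemma 2.1.** *There are integers $a,c\ge1$ such that, if $N\in\mathcal M$ or $N^*\in\mathcal M$, then $N$ is covered by at most $(r(N)+1)^c$ flats of rank at most $a$.*

*Proof.* For large $a$, the class $\mathcal M$ omits the self-dual matroid $U_{a+1,2a+2}$. Duality preserves representability over any given field. So the cited theorem applies to both $\mathcal M$ and its dual class. Replace the covering sets by their closures. ∎

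This is the only structural result about $\mathcal M$ that we use.

### 2.2 Circuit Overlap Properties

We first show that a set not much larger than the girth has small nullity. The sampling step follows Dudley's packing argument [Dud78].

**Lemma 2.2.** *There is an integer $b\ge1$ with the following property. If $M\in\mathcal M$ has girth at least $\ell$, and $|X|\le\beta\ell$ with $\beta\ge2$, then $\nu(X)\le\beta^b$.*

*Proof.* Write $\nu=\nu(X)$. Since $\beta\ge2$, it suffices to prove $\nu=O(\beta^{2c})$. This is immediate if $\ell<2(a+1)$ or $\nu\le a$, so assume that neither holds.

Let $B$ be a basis of $X$ and put $Y=X\setminus B$, so $|Y|=\nu$. Draw $a+1$ batches, each consisting of
$$h=\lceil2\beta(a+2)\ln\nu\rceil$$
independent uniform elements of $B$. Let $D$ be the set of all drawn elements.

Fix $A\subseteq Y$ with $|A|=a+1$. The set $B\cup A$ has nullity $a+1$. Each of its circuits has at least $\ell/2$ elements in $B$, and $|B|\le\beta\ell$.

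Delete the batches from $B\cup A$ in order. If a circuit remains before some batch, that batch misses it with probability at most $e^{-h/(2\beta)}\le\nu^{-a-2}$. A batch that hits a remaining circuit lowers the nullity. Hence $(B\setminus D)\cup A$ is dependent with probability at most $(a+1)\nu^{-a-2}$.

Since $(a+1)\binom{\nu}{a+1}\le\nu^{a+1}$, some outcome $D$ makes $(B\setminus D)\cup A$ independent for every $A$. The minor $(M|X)/(B\setminus D)$ then has rank $|D|$, and any $a+1$ elements of $Y$ are independent in it. So each of its flats of rank at most $a$ contains at most $a$ elements of $Y$. By Lemma 2.1,
$$\nu\le a\big((a+1)h+1\big)^c=O\big((\beta\ln\nu)^c\big).$$
Finally, $(\ln\nu)^c=O(\sqrt\nu)$, which gives $\nu=O(\beta^{2c})$. ∎

Given circuits $C_1,\dots,C_j$, the *pattern* of an element $e$ is the set $\{i:e\in C_i\}$.

**Lemma 2.3.** *Let $M\in\mathcal M$ have girth at least $\ell$, and let $C_1,\dots,C_j$ be circuits of size at most $2\ell$. The elements of $M$ have at most*
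$$P(j):=1+\big((2j)^b+1\big)^c(j+1)^a$$
*distinct patterns.*

*Proof.* Put $X=\bigcup_iC_i$ and $N=(M|X)^*$. By Lemma 2.2, $r(N)=\nu(X)\le(2j)^b$. By Lemma 2.1, $X$ is covered by at most $((2j)^b+1)^c$ flats of $N$ of rank at most $a$. Elements outside $X$ have the empty pattern. It therefore suffices to show that each covering flat $F$ has at most $(j+1)^a$ patterns.

Each set $H_i=X\setminus C_i$ is a hyperplane of $N$. For $e\in F$, define
$$F_e=F\cap\bigcap_{i:\,e\in H_i}H_i.$$
We have $e\in H_i$ if and only if $F_e\subseteq H_i$. Thus $F_e$ determines the pattern of $e$.

Form this intersection one hyperplane at a time. Every step that changes the current flat lowers its rank. So $F_e$ is the intersection of $F$ with at most $a$ of the $H_i$, and there are at most $(j+1)^a$ possibilities for it. ∎

### 2.3 Circuit Counting Bound

A family of sets *shatters* $T$ if every subset of $T$ is the intersection of $T$ with a member of the family. By the Sauer–Shelah lemma [Sau72], a family on at most $m$ points that shatters no $d$-element set has at most $\sum_{i<d}\binom mi\le m^d$ members.

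**Lemma 2.4.** *There is an integer $d$ such that every $M\in\mathcal M$ of girth at least $\ell$ has at most $m^d$ circuits of size at most $2\ell$.*

*Proof.* Since $P$ is a polynomial, we can fix $j$ with $P(j)<2^j$. Put $d=2^j$.

Suppose the circuits of size at most $2\ell$ shatter a $d$-element set. Following the standard duality argument for VC-dimension, index this set as $\{e_J:J\subseteq[j]\}$. For each $i$, choose such a circuit $C_i$ meeting it in exactly $\{e_J:i\in J\}$. Then $e_J$ has pattern $J$, so all $2^j$ patterns occur. This contradicts Lemma 2.3, and the Sauer–Shelah lemma gives the bound. ∎

### 2.4 Sampling

Put $\kappa=2(d+2)$.

**Lemma 2.5.** *Let $M\in\mathcal M$ have girth at least $g>0$, and let $p\le m^{-\kappa/g}$. A $p$-sample is independent with probability at least $1-1/m$.*

*Proof.* Girth is always at least $1$, so we may assume $g\ge1$. Sample in stages $i=0,1,\dots,\lfloor\log_2m\rfloor$. Stage $i$ keeps each remaining element with probability
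$$p_i=m^{-(d+2)/(2^ig)}.$$

Suppose the remaining restriction has girth at least $2^ig$ before stage $i$. By Lemma 2.4, it has at most $m^d$ circuits of size at most $2^{i+1}g$. Each survives the stage with probability at most $m^{-d-2}$. So the new girth exceeds $2^{i+1}g$, except with probability at most $m^{-2}$.

There are at most $m$ stages. With probability at least $1-1/m$, the final set has girth greater than $m$ and is therefore independent. This set is a sample of rate $\prod_ip_i\ge m^{-\kappa/g}\ge p$. Lowering the rate only makes independence more likely. ∎

Next we preserve one chosen circuit while destroying almost all other dependencies.

**Lemma 2.6.** *Let $M\in\mathcal M$ have girth at least $\ell$, and let $C$ be a circuit of size at most $\alpha\ell$, where $\alpha\ge2$ is an integer. Put $s=(\alpha+1)^b$ and $p=m^{-\kappa s/\ell}$. With probability at least $\frac12m^{-\kappa s\alpha}$, a $p$-sample $S$ has a subset $Z$ with $|Z|<s$ such that $C$ is the only circuit in $S\setminus Z$.*

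*Proof.* Start with $X=C$. While $M/X$ has a circuit of size less than $\ell/s$, add that circuit to $X$. By (1), each step raises $\nu(X)$ by one. After $s$ steps we would have $|X|\le(\alpha+1)\ell$ and $\nu(X)=s+1$, contradicting Lemma 2.2. So the process stops with $\nu(X)\le s$, and $M/X$ then has girth at least $\ell/s$.

The event $C\subseteq S$ has probability at least $m^{-\kappa s\alpha}$. By Lemma 2.5, $S\setminus X$ is independent in $M/X$ with probability at least $1/2$. These events involve disjoint sets of elements, so they are independent.

When both occur, (1) gives $\nu(S)\le\nu(S\cup X)=\nu(X)\le s$. Choose $e\in C$ and extend $C-e$ to a basis $B$ of $S$. The only circuit in $B+e$ is $C$, and $Z=S\setminus(B+e)$ has $\nu(S)-1<s$ elements. ∎

### 2.5 Final Circuit Recovery Algorithm

We use the single-circuit test of [KPS25b]. To *test* a set $T$, query $T$ and all the sets $T-e$ with $e\in T$. The set $T$ contains exactly one circuit if and only if $T$ is dependent and some $T-e$ is independent. In that case the circuit is $\{e\in T:T-e\text{ is independent}\}$.

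> **Algorithm 1: RecoverCircuits$(E',\ell,\alpha)$**
>
> 1. With $s,p$ as in Lemma 2.6, draw $2m^{\kappa s\alpha+5}$ independent $p$-samples of $E$.
> 2. For every sample $S$ and every $Z\subseteq E$ with $|Z|<s$, test $(S\cap E')\setminus Z$ in parallel.
> 3. Return all circuits found.

**Lemma 2.7.** *Algorithm 1 uses one round of at most $m^{\alpha^{b'}}$ queries, for a constant $b'$, and returns only circuits. If $M|E'$ has girth at least $\ell$, each of its circuits of size at most $\alpha\ell$ is missed with probability at most $e^{-m^5}$.*

*Proof.* There are at most $2m^{\kappa s\alpha+5}\cdot m^s\cdot(m+1)$ queries. This is at most $m^{\alpha^{b'}}$ for a suitable constant $b'$, since $\alpha,m\ge2$. The probability bound follows by applying Lemma 2.6 in $M|E'$ to each sample. ∎

For fixed $\alpha$ the algorithm runs in polynomial time. Rounding $p$ slightly down to a dyadic rational affects only the constants.

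### 2.6 Finding the Basis

Fix an ordering of $E$. We remove circuits by the rule of [KUW88].

> **Algorithm 2: FindBasis$(E,\alpha)$**
>
> 1. Set $E'=E$.
> 2. For $\ell=1,\alpha,\alpha^2,\dots$ with $\ell\le m$, run RecoverCircuits$(E',\ell,\alpha)$, and delete from $E'$ the largest element of each returned circuit.
> 3. Query $E'$. Return it if it is independent, and otherwise report failure.

*Proof of Theorem 1.2, randomized part.* Every deleted element is spanned by smaller elements. By induction along the ordering, $E'$ always spans $M$. Hence any returned set is a basis.

Suppose an iteration begins with girth at least $\ell$ and misses no circuit of size at most $\alpha\ell$. It then ends with girth greater than $\alpha\ell$. In the last iteration $\alpha\ell>m$, so if every iteration succeeds, the final set is independent. There are at most $m$ iterations and $2^m$ circuits. The failure probability is therefore at most $m2^me^{-m^5}\le2^{-m}$.

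Take $K_0\ge\max\{12,2^{b'}\}$ and $\alpha=\lfloor K^{1/b'}\rfloor$. Each round has at most $m^K$ queries, and the number of rounds is $\lfloor\log_\alpha m\rfloor+2=O(\log m/\log K)$. ∎

## 3 Derandomization

### 3.1 Universal Query Sets for Representable Matroids

We use the union bound over matroids from [KPS25b].

*Proof of Theorem 1.2, deterministic part.* For $m\ge12$, at most $2^{m^3/4}$ matroids on $[m]$ are representable over some field [Nel18]. Draw the samples for every value of $\ell$ in advance.

Apply Lemma 2.7 to every representable $M\in\mathcal M$ on $[m]$, every $\ell$, every restriction of girth at least $\ell$, and every circuit of size at most $\alpha\ell$ in that restriction. The probability that any of these circuits is missed is at most
$$2^{m^3/4}\cdot m\cdot4^m\cdot e^{-m^5}<1.$$
So one fixed choice of samples works for all these matroids. ∎

### 3.2 Spectral Certificates for Regular Matroids

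To construct the queries explicitly, we certify spanning sets in the dual matroid by matrices of polynomial dimension. These matrices appear only in the analysis. The *cogirth* of $N$ is the girth of $N^*$.

**Definition 3.1.** A *$\delta$-certificate* for a matroid $N$ on $E$ is a family $(A_e)_{e\in E}$ of real positive semidefinite $n\times n$ matrices, with $n\le4|E|^2$, such that:

1. $\sum_eA_e=I$, and $\|A_e\|\le\delta$ for every $e$;
2. a set $D$ spans $N$ whenever $\sum_{e\in D}A_e$ is nonsingular.

When $N$ has rank zero, we allow $n=0$.

**Claim 3.2.** *A graphic or cographic matroid $N$ of cogirth at least $g>0$ has a $(4/g)$-certificate.*

*Proof.* If $g\le4$, take the coordinate projections of $\mathbb R^E$. So assume $g>4$ and $r(N)>0$.

Suppose $N$ is the cographic matroid of a graph $G$. Then $G$ has girth at least $g$, and a set spans $N$ exactly when it meets every cycle of $G$. Put $h=\lceil g/2\rceil-1\ge g/4$. Since $2h<g$, a path with $h$ edges is determined by its ends. Thus there are at most $4|E|^2$ such paths, and every cycle contains one. Let $A_e$ be the diagonal matrix indexed by these paths, with entry $1/h$ at each path containing $e$ and zero elsewhere. Both conditions hold.

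Suppose instead that $N$ is the graphic matroid of $G$, which we may take to be connected. We reweight the edges by a maximum-entropy argument; compare [AGMOS17, PVZ26]. Let $v_e$ be the signed incidence vector of $e$, with one fixed vertex coordinate removed. For $y\in\mathbb R_{\ge0}^E$, put
$$L(y)=\sum_e\exp(-y_e)\,v_ev_e^{\mathsf T},\qquad \Phi(y)=\ln\det L(y)+\frac4g\,y(E).$$

By the Nash-Williams–Tutte theorem, a $2k$-edge-connected graph has $k$ edge-disjoint spanning trees. Doubling the edges of $G$ thus gives $\lceil g\rceil$ spanning trees that use each edge at most twice. One of them has $y$-weight at most $2y(E)/g$. The matrix-tree theorem says that $\det L(y)=\sum_T\exp(-y(T))$, summed over spanning trees. Hence $\Phi(y)\ge2y(E)/g$, and $\Phi$ attains its minimum on $\mathbb R^E_{\ge0}$.

At a minimizer every partial derivative is nonnegative, which means that $\exp(-y_e)\,v_e^{\mathsf T}L^{-1}v_e\le4/g$. The matrices
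$$A_e=\exp(-y_e)\,L^{-1/2}v_ev_e^{\mathsf T}L^{-1/2}$$
therefore satisfy the first condition. They satisfy the second because the vectors $v_e$ represent $N$. ∎

We use Truemper's form of Seymour's theorem, as stated in [GTV21, Theorem 6.19]. Call a matroid *basic* if it is graphic, cographic, or the ten-element matroid $R_{10}$. A connected regular matroid that is not basic is a $k$-sum of a basic matroid and a regular matroid, with $k\in\{2,3\}$.

We also use standard properties of such a sum. Let $Y_0$ be the set of elements contributed by the basic summand. The restriction to $Y_0$ is a restriction of that summand. We have $|Y_0|\ge2$ if $k=2$, and $|Y_0|\ge4$ if $k=3$. Finally, $\lambda(Y_0)\le k-1$, where
$$\lambda(Y)=r(Y)+r(E\setminus Y)-r(E).$$

**Claim 3.3.** *A regular matroid $N$ of positive rank and cogirth at least $g$ has a graphic or cographic restriction of positive rank and cogirth at least $g/30$.*

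*Proof.* Take a connected component of the simplification of $N$. If it is basic, let $Y_0$ be its ground set. Otherwise, take $Y_0$ as above. In that case $r(Y_0)\ge k$, since the component is simple and binary.

Let $Y$ be the union of the parallel classes of $N$ that meet $Y_0$. In both cases $\lambda(Y)\le2$ and $\lambda(Y)<r(Y)$.

Starting with $X=Y$, repeatedly remove from $X$ a cocircuit of $N|X$ of size less than $g/3$. Each removal lowers $r(X)$ by one. Suppose that $\lambda(Y)+1$ removals occur, and let $Z$ be their union. Then $|Z|<g$, and
$$r(E\setminus Z)\le r(Y)-\lambda(Y)-1+r(E\setminus Y)<r(E).$$
So $Z$ contains a cocircuit of $N$, a contradiction. The process thus stops with $r(X)>0$ and with $N|X$ of cogirth at least $g/3$.

Graphic and cographic matroids are closed under restriction and parallel extension, so we are done unless the basic matroid is $R_{10}$. In that case $X$ has at least $g/3$ elements in at most ten parallel classes. Its largest parallel class is the required restriction. ∎

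**Lemma 3.4.** *A regular matroid $N$ of cogirth at least $g$ has a $(120/g)$-certificate.*

*Proof.* Induct on the rank; rank zero is trivial. Choose $X$ by Claim 3.3. Then $N|X$ has such a certificate by Claim 3.2. So does $N/X$ by induction, since its cocircuits are cocircuits of $N$.

Place the two certificates in separate diagonal blocks. Their dimensions sum to at most $4|E|^2$. If $D\cap X$ spans $N|X$ and $D\setminus X$ spans $N/X$, then $D$ spans $N$. ∎

### 3.3 Explicit Query Sets

We take unions of pairwise independent samples along an expander walk. The analysis is a matrix version of the usual hitting estimate, in the spirit of [GLSS18].

**Lemma 3.5.** *Given integers $1\le\ell\le m$, one can construct in $\mathrm{poly}(m)$ time a list of subsets of $[m]$ with the following property. Let $C\subseteq[m]$ have size at most $3\ell/2$, and let $N$ be a matroid on $[m]\setminus C$ with a $(480/\ell)$-certificate. Then some listed set avoids $C$ and spans $N$.*

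*Proof.* Put $\eta=1/16000$, and let $\rho$ be a power of two with $1/(8\ell)<\rho\le1/(4\ell)$. Identify $[m]$ with a subset of a field $\mathbb F$ of characteristic two and size between $8m$ and $16m$. Fix $\Gamma\subseteq\mathbb F$ of density $\rho$. For $x=(u,w)\in V:=\mathbb F^2$, let
$$R_x=\{e\in[m]:ue+w\in\Gamma\}.$$
For uniform $x$, the events $e\in R_x$ are pairwise independent and have probability $\rho$.

Let $J$ be the averaging operator on $V$. A constant power of the Gabber–Galil graph [GG81] is an explicit regular graph on $V$, of constant degree, whose walk operator $W$ satisfies $\|W-J\|\le\eta/4$. We list the sets $R_{x_1}\cup\dots\cup R_{x_t}$ for all walks $x_1,\dots,x_t$, where $t=O(\log m)$ is odd and is chosen below. The list has polynomial size.

*One step.* Let $U=\{x:R_x\cap C=\emptyset\}$. Its density $\mu$ is at least $1-\rho|C|\ge1/2$. Define
$$T_x=\rho^{-1}\sum_{e\in R_x\setminus C}A_e,$$
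and let $\Pi_x$ be the orthogonal projection onto the range of $T_x$. Pairwise independence and the inequality $\mathbf 1_U(x)\ge1-|R_x\cap C|$ give
$$\mathbb E[\mathbf 1_UT_x]\succeq(1-\rho|C|)I\succeq\tfrac12I,\qquad
\mathbb E[T_x^2]\preceq I+\rho^{-1}\sum_eA_e^2\preceq4000I.$$
Since $2z-z^2\le1$, we have $\Pi_x\succeq2\varepsilon T_x-\varepsilon^2T_x^2$. Taking $\varepsilon=1/8000$ gives $\mathbb E[\mathbf 1_U\Pi_x]\succeq\eta I$. Thus the projections $Q_x=\mathbf 1_U(x)(I-\Pi_x)$ satisfy
$$\mathbb E\,Q_x\preceq(\mu-\eta)I.$$

*Bad walks.* Call a walk *bad* if it stays in $U$ but its set $D$ does not span $N$. For a bad walk, some unit vector is annihilated by every $A_e$ with $e\in D$. Every $Q_{x_i}$ fixes this vector, so $\|Q_{x_t}\cdots Q_{x_1}\|_F^2\ge1$.

Consider functions $f:V\to\mathbb R^{n\times n}$, with $\|f\|^2=\mathbb E_x\|f(x)\|_F^2$. The map $(\mathcal Pf)(x)=Q_xf(x)Q_x$ is an orthogonal projection. A constant function with value $Z$ satisfies
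$$\|\mathcal PZ\|^2\le\mathbb E\|Q_xZ\|_F^2\le(\mu-\eta)\|Z\|_F^2.$$
Hence $\|\mathcal PJ\mathcal P\|=\|\mathcal PJ\|^2\le\mu-\eta$, and so $\|\mathcal PW\mathcal P\|\le\mu-3\eta/4$. For a uniformly random walk,
$$\Pr[\text{bad}]\le\mathbb E\|Q_{x_t}\cdots Q_{x_1}\|_F^2
=\langle I,(\mathcal PW\mathcal P)^{t-1}\mathcal PI\rangle
\le n(\mu-3\eta/4)^{t-1}.$$

*Walks that avoid $C$.* Let $W_U$ be $W$ with all rows and columns outside $U$ set to zero. We have $\|\mathbf 1_U\|^2=\mu$ and $\langle\mathbf 1_U,W_U\mathbf 1_U\rangle\ge\mu(\mu-\eta/4)$. Since $t-1$ is even, Jensen's inequality in an eigenbasis of $W_U$ gives
$$\Pr[\text{the walk stays in }U]=\langle\mathbf 1_U,W_U^{t-1}\mathbf 1_U\rangle\ge\mu(\mu-\eta/4)^{t-1}.$$

The ratio of the first bound to the second is at most $8m^2(1-\eta/2)^{t-1}$. This is less than $1$ for a suitable odd $t=O(\log m)$. So some walk stays in $U$ and is not bad. ∎

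*Proof of Theorem 1.4.* Let the current restriction $M$ have ground set $E$ and girth at least $\ell$, where $\ell\le|E|$. Let $C$ be a circuit of size at most $3\ell/2$.

Every circuit $Y$ of $M/C$ has the form $C'\setminus C$ for a circuit $C'\ne C$ of $M$. Since $M$ is binary, $C'\triangle C$ is dependent. Therefore
$$2|Y|+|C|=|C'|+|C'\triangle C|\ge2\ell,$$
and $|Y|\ge\ell/4$. By Lemma 3.4, the matroid $(M/C)^*$ has a $(480/\ell)$-certificate.

By Lemma 3.5, some listed set $D$ avoids $C$ and spans $(M/C)^*$. Equivalently, $E\setminus(C\cup D)$ is independent in $M/C$. By (1), $C$ is the only circuit in $E\setminus D$.

Testing the complements of all listed sets thus finds every circuit of size at most $3\ell/2$ in one round. Delete the largest element of each circuit found, which preserves the rank, and replace $\ell$ by $\lfloor3\ell/2\rfloor+1$. Starting from $\ell=1$, after $O(\log m)$ rounds $\ell$ exceeds the number of remaining elements. Those elements form a basis. ∎

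## 4 Lower Bounds

Our instances adapt the disjoint cycles of [KPS25b] and the partition matroids of [KUW88]. We take $m$ sufficiently large throughout.

Each element independently chooses a uniform *level* in $[t]$, and then some private random data. The elements of level $i$ form a set $E_i$, and their data define a matroid $M_i$ on $E_i$. The input is $M_1\oplus\dots\oplus M_t$.

The *history* $\mathcal H_j$ consists of $E_1,\dots,E_j$ and their data. Given $\mathcal H_{j-1}$, the remaining elements have independent uniform levels in $\{j,\dots,t\}$. Call $\mathcal H_{j-1}$ *balanced* if at least $(t-j+1)m/(2t)$ elements remain.

**Definition 4.1.** The distribution is *$\delta$-local* if, for every $j<t$, every balanced $\mathcal H_{j-1}$, and every fixed set $Q$, one of the following events has conditional probability at least $1-\delta$:

- (a) $Q\cap E_j$ is dependent.
- (b) $Q\cap E_i$ is independent for every $i>j$, and $Q\cap E_t$ does not span $M_t$.

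**Lemma 4.2.** *On a $\delta$-local distribution with $t\ge2$, an algorithm with $t-2$ rounds of at most $m^K$ queries finds a basis with probability at most $tm^K\delta+te^{-m/(8t)}$.*

*Proof.* Fix the algorithm's coins, and run it against the following simulated oracle. In round $j$, answer "dependent" to a query $Q$ if event (a) has conditional probability at least $1-\delta$ given $\mathcal H_{j-1}$. Otherwise, report whether $Q\cap(E_1\cup\dots\cup E_j)$ is independent.

By induction, the queries of round $j$ are determined by $\mathcal H_{j-1}$, and their simulated answers by $\mathcal H_j$. Given a balanced history, each simulated answer is therefore wrong with probability at most $\delta$.

The simulated output is determined by $\mathcal H_{t-2}$. Apply Definition 4.1 to it with $j=t-1$. Either event prevents it from being a basis. So, given a balanced history, it is a basis with probability at most $\delta$.

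If no simulated answer is wrong, the real and simulated runs agree. By a Chernoff bound, every level has at least $m/(2t)$ elements except with probability $te^{-m/(8t)}$, and then all histories are balanced. A union bound finishes the proof. ∎

**Lemma 4.3.** *For $2\le K\le m$, finding a basis of a direct sum of circuits with $m^K$ queries per round requires $\Omega(\log m/\log K)$ rounds.*

*Proof.* At least one round is always needed, so assume $K\le m^{1/10}$. Put
$$\gamma=16(\lceil K\rceil+3),\qquad n_i=\gamma^{t-i}\lceil m^{1/4}\rceil,$$
where $t$ is largest subject to $n_1\le\sqrt m$. Then $t\ge3$ and $t=\Theta(\log m/\log K)$.

Each element of level $i$ chooses uniformly among $n_i$ buckets. Every nonempty bucket is a circuit, and $M_i$ is the direct sum of these circuits.

Fix a balanced $\mathcal H_{j-1}$ and a set $Q$. Write the number of remaining elements *outside* $Q$ as $(t-j+1)x$. Call a bucket *hit* if it receives one of these elements.

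*Case 1: $x\le\frac14n_j\ln n_j$.* A given bucket of level $j$ is not hit with probability at least $e^{-2x/n_j}\ge n_j^{-1/2}$. Bucket occupancies are negatively associated [DR98]. So all $n_j$ buckets are hit with probability at most
$$(1-n_j^{-1/2})^{n_j}\le e^{-m^{1/8}}.$$
By balance, some bucket of level $j$ is empty with probability at most $\sqrt m\,e^{-\sqrt m/(2t)}$. Outside these two events, $Q$ contains an entire nonempty bucket, and (a) holds.

*Case 2: $x>\frac14n_j\ln n_j$.* A given bucket of level $i>j$ is not hit with probability at most
$$e^{-x/n_i}\le n_j^{-\gamma/4}\le m^{-K-3}.$$
There are at most $m$ such buckets. If all of them are hit, then $Q\cap E_i$ is independent for every $i>j$.

Moreover, $|E_t\setminus Q|$ is binomial with mean $x\ge2n_t$, so it exceeds $n_t$ except with probability $e^{-n_t/4}$. In that event $Q$ omits two elements of one bucket, and $Q\cap E_t$ does not span $M_t$. This gives (b).

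Since $K\le m^{1/10}$, the distribution is $2m^{-K-2}$-local. By Lemma 4.2, an algorithm with $t-2$ rounds succeeds with probability $o(1)$. ∎

**Lemma 4.4.** *Fix $K\ge1$ and a finite field $\mathbb F$. With $m^K$ queries per round, $\Omega((m/\log m)^{1/3})$ rounds are required both for direct sums of uniform matroids and for $\mathbb F$-representable matroids.*

*Proof.* Put $\Delta=32t\lceil(K+4)\ln m\rceil$, where $t$ is largest subject to $4t^2\Delta\le m$. Then $t=\Theta((m/\log m)^{1/3})$.

For the first statement, which is due to [KUW88], let $M_i$ be uniform of rank $\min\{i\Delta,|E_i|\}$. For the second, give each element of level $i$ a uniform vector in $\mathbb F^{i\Delta}$. Both models have the following properties:

- Any set of more than $i\Delta$ elements of $E_i$ is dependent.
- Given the levels, a fixed set of at most $(i-\frac14)\Delta$ elements of $E_i$ is independent except with probability $2^{-\Delta/4}$.

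Fix a balanced $\mathcal H_{j-1}$ and a set $Q$. Write the number of remaining elements *inside* $Q$ as $(t-j+1)x$. For each $i\ge j$, the variable $|Q\cap E_i|$ is binomial with mean $x$.

If $x\ge(j+\frac12)\Delta$, a Chernoff bound gives $|Q\cap E_j|>j\Delta$ except with probability $e^{-\Delta/(8t)}$. This implies (a).

Otherwise, for each $i>j$, we have $|Q\cap E_i|<(j+\frac34)\Delta$ except with probability $e^{-\Delta/(32t)}$. By balance, $|E_t|$ has mean at least $2t\Delta$, so $|E_t|\ge t\Delta$ except with probability $e^{-t\Delta/4}$.

Condition on levels satisfying these bounds, and enlarge $Q$ by the first element of $E_t\setminus Q$. The enlarged set has at most $(i-\frac14)\Delta$ elements in each level $i>j$. It is therefore independent in all these levels, except with probability $t2^{-\Delta/4}$. This implies (b).

The distribution is thus $\delta$-local with $\delta=3te^{-\Delta/(32t)}\le3tm^{-K-4}$. By Lemma 4.2, an algorithm with $t-2$ rounds succeeds with probability $o(1)$. ∎

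*Proof of Theorem 1.3.* If all circuits have size at most $k$, query every set of size at most $k$ and delete the largest element of every circuit. This finds a basis in one round.

If $\mathcal M$ has arbitrarily large circuits, its closure properties imply that it contains every direct sum of circuits. Part 2 then follows from Lemma 4.3 and Theorem 1.2.

If $\mathcal M$ is not tame, it contains all direct sums of uniform matroids, or all matroids representable over some finite field. Part 3 follows from Lemma 4.4. ∎

## 5 Applications to Circuit Counting and Girth

To obtain an exponent linear in $\alpha$, we use a form of Samorodnitsky's inequality for weight distributions of codes [Sam20]. We include a short proof.

**Lemma 5.1.** *Let $f:2^E\to\mathbb R$ satisfy $0\le f(S+e)-f(S)\le1$ for all $S$ and $e$. Let $q>1$ and $p\in[0,1]$, and put $\theta=(q^p-1)/(q-1)$. If $S_\theta$ and $S_p$ are samples of $E$ with the indicated rates, then*
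$$\mathbb E\,q^{f(S_\theta)}\le q^{\mathbb Ef(S_p)}.$$

*Proof.* Induct on $|E|$; the empty case is trivial. Fix $e\in E$ and let $S$ be a $\theta$-sample of $E-e$. Put $Z_0=\mathbb E\,q^{f(S)}$ and $Z_1=\mathbb E\,q^{f(S+e)}$, so that $Z_1/Z_0\in[1,q]$.

On $[1,q]$ we have $1-\theta+\theta z\le z^p$, since equality holds at both ends and the right side is concave. Hence
$$\mathbb E\,q^{f(S_\theta)}=(1-\theta)Z_0+\theta Z_1\le Z_0^{1-p}Z_1^p.$$
Now apply the induction hypothesis to $f(\cdot)$ and $f(\cdot+e)$ on $E-e$. ∎

*Proof of Theorem 1.5.* We may round $\alpha$ up to an integer. By Lemma 2.7 and a union bound, some run of Algorithm 1 with $\ell=g$ returns every circuit of size at most $\alpha g$. Each test returns at most one circuit, so there are at most $m^{\alpha^{b'}}$ of them.

Now let $M$ be $\mathbb F_q$-representable, and let $n_\alpha$ be the number of these circuits. Apply Lemma 5.1 with $f=\nu$ and $p=m^{-\kappa/g}$. Lemma 2.5 gives $\mathbb E\,\nu(S_p)\le1$. The circuits in a set $S$ are supports of distinct vectors in a kernel of dimension $\nu(S)$, so there are at most $q^{\nu(S)}$ of them. Therefore
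$$n_\alpha\theta^{\alpha g}\le\mathbb E\,q^{\nu(S_\theta)}\le q.$$

To bound $\theta$, write $\theta=\sum_{k\ge1}w_kp^k$, where $w_k=(\ln q)^k/(k!(q-1))$. These weights sum to $1$, and $\sum_kkw_k=q\ln q/(q-1)\le2\ln q$. Jensen's inequality gives $\theta\ge p^{2\ln q}$. Thus
$$n_\alpha\le q\,m^{2\kappa\alpha\ln q}=m^{O(\alpha\log q)}.$$

For the converse, $U_{k,2k}$ has $\binom{2k}{k+1}$ minimum circuits. Over $\mathbb F_q$, consider the Reed–Muller code of degree $k(q-1)$ in $2k$ variables. It has length $m=q^{2k}$ and minimum distance $q^k$, and it contains the indicator of every $k$-dimensional subspace. There are at least $q^{k^2}=m^{k/2}$ such subspaces. Each is a minimum circuit in the matroid of a parity-check matrix of the code. ∎

*Proof of Corollary 1.6.* Run Algorithm 1 with $E'=E$ and $\alpha=2$, for all $\ell\in[m]$ simultaneously. Output a smallest circuit found. Every set returned is a circuit. If $M$ has a circuit, the run in which $\ell$ equals the girth finds a minimum one with probability at least $1-e^{-m^5}$. ∎

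## 6 Conclusions

Logarithmically many rounds suffice for basis finding in every tame class. Among classes closed under minors and direct sums, all others require polynomially many rounds.

We leave three questions open.

1. Can Theorem 1.2 be made deterministic for non-representable matroids?
2. Can the query sets of Section 3.1 be constructed in polynomial time for every proper minor-closed class of binary matroids? This would prove the deterministic form of the conjecture of [GGW15], which we do not settle.
3. Does the counting bound $m^{O(\alpha)}$ hold in every tame class, without representability over a fixed finite field?

## References

Entries marked † are cited from memory for credit only. No proof depends on them.

- [AGMOS17] A. Asadpour, M. Goemans, A. Mądry, S. Oveis Gharan, A. Saberi. An $O(\log n/\log\log n)$-approximation algorithm for the asymmetric traveling salesman problem. *Oper. Res.*, 2017.
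- [CCZ26] K. Chandrasekaran, C. Chekuri, W. Zhu. Random deletion for circuits in regular matroids. arXiv:2610.33918.
- [DHKMU25] J. Davies, M. Hatzel, K. Knauer, R. McCarty, T. Ueckerdt. Girth in $GF(q)$-representable matroids. arXiv:2504.21797.
- [DR98] D. Dubhashi, D. Ranjan. Balls and bins: a study in negative dependence. *Random Structures Algorithms*, 1998.
- [Dud78] R. Dudley. Central limit theorems for empirical measures. *Ann. Probab.*, 1978.
- [GG81] O. Gabber, Z. Galil. Explicit constructions of linear-sized superconcentrators. *JCSS*, 1981.
- [GGW15] J. Geelen, B. Gerards, G. Whittle. The highly connected matroids in minor-closed classes. arXiv:1312.5012.
- [GK18] J. Geelen, R. Kapadia. Computing girth and cogirth in perturbed graphic matroids. arXiv:1504.07647.
- [GLSS18] A. Garg, Y. T. Lee, Z. Song, N. Srivastava. A matrix expander Chernoff bound. *STOC*, 2018.
- [GN15] J. Geelen, P. Nelson. Projective geometries in exponentially dense matroids. I. *JCTB*, 2015. arXiv:1209.1496.
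- [GTV21] R. Gurjar, T. Thierauf, N. Vishnoi. Isolating a vertex via lattices: polytopes with totally unimodular faces. *SIAM J. Comput.*, 2021. Numbering as in arXiv:1708.02222.
- [KPS25a] S. Khanna, A. Putterman, J. Song. On the parallel complexity of finding a matroid basis. *FOCS*, 2025.
- [KPS25b] S. Khanna, A. Putterman, J. Song. Optimal parallel basis finding in graphic and related matroids. arXiv, November 2025.
- [KPS26]† S. Khanna, A. Putterman, J. Song. A near-optimal parallel algorithm for finding matroid bases. Preprint, 2026.
- [KUW88] R. Karp, E. Upfal, A. Wigderson. The complexity of parallel search. *JCSS*, 1988.
- [Nel18] P. Nelson. Almost all matroids are nonrepresentable. *Bull. London Math. Soc.*, 2018.
- [Oxl11] J. Oxley. *Matroid Theory*, second edition. Oxford University Press, 2011.
- [PVZ26]† A. Putterman, S. Vadhan, V. Zaripov. Bounded independence edge sampling for combinatorial graph properties. Preprint, 2026.
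- [Sam20] A. Samorodnitsky. An upper bound on $\ell_q$ norms of noisy functions. *IEEE Trans. Inform. Theory*, 2020.
- [Sau72] N. Sauer. On the density of families of sets. *JCTA*, 1972.
- [Str26] R. Streit. Asymptotically optimal bounds for counting near-minimum circuits in regular matroids. arXiv:2611.15755.
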